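\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,esint,mathrsfs}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\sN}{{\mathscr N}}
\newcommand{\e}{\varepsilon}
\newcommand{\Id}{{\rm Id}}
\newcommand{\loc}{{\textup{loc}}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Unique continuation in codimension two]{Harmonic and Constraint Maps:\\ Unique Continuation in Codimension Two}
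\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Figalli, Guerra, Kim and Shahgholian proved that the gradient of a minimizing harmonic or constraint map is an $A_\infty$-weight. We strengthen this to a Remez inequality for sets of any dimension larger than $n-2$, with an exponent that is linear in the doubling index. The dimension and the linear dependence are both optimal. We also find the sharp range of $A_p$ classes allowed by the growth of the energy, and we show that the Remez inequality holds for stationary harmonic maps exactly when the target has no harmonic two-spheres. The main ingredient is a cone splitting lemma that is uniform in the frequency. It also yields the conjecture of Logunov and Malinnikova on propagation of smallness for gradients of solutions to elliptic equations with Lipschitz coefficients.
\end{abstract}

\maketitle
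\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article studies how small the gradient of a harmonic map, or of a constraint map, can be on a thin set. Both kinds of maps are critical points of
\[
\cE[u]=\int_\Omega|Du|^2\,dx,\qquad \Omega\subset\R^n,\quad n\geq2,
\]
under a restriction on the image. A \emph{harmonic map} takes values in a smooth closed connected manifold $N\subset\R^m$. A \emph{constraint map} takes values in $\overline M$, where $M\subset\R^m$ is a smooth domain with compact complement.

Near a regular point such a map satisfies $|\Delta u|\leq c|Du|$, so Aronszajn's unique continuation principle (UCP) applies \cite{A}. However, $c$ degenerates at the singular set $\Sigma(u)$, and this makes quantitative statements delicate. Han and Lin \cite{HL} estimated the $\cH^{n-2}$-measure of $\{Du=0\}$ for minimizing harmonic maps. Figalli, Guerra, Kim and Shahgholian \cite{FGKS1} showed that a small negative power of $|Du|$ is integrable across $\Sigma(u)$, and used this to separate singularities from free boundaries. They later obtained the following scale-invariant form of their estimate.

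\begin{thm}[{\cite[Theorems 1.4 and 6.3, Remark 6.10]{FGKS2}}]\label{thm:old}
Let $u$ be a minimizing harmonic or constraint map in $B_4$, with $\|u\|_{W^{1,2}(B_4)}\leq\Lambda$ and with energy at least $\lambda>0$ in some unit ball centered in $B_2$. Then $|Du|\in A_\infty(B_1)$, with constants depending only on $\lambda,\Lambda,n$ and the target.
\end{thm}

This leaves three questions open. The $A_\infty$ condition gives no information on sets of measure zero, such as hypersurfaces. The dependence on $\lambda$ comes from compactness, so there is no rate as $\lambda\to0$. Finally, one would like to know to what extent minimality is needed. We address all three.

\begin{defn}\label{def:adm}
We call $u$ \emph{admissible} if it is a minimizing harmonic map, a minimizing constraint map, or a stationary harmonic map into a target $N$ for which every smooth harmonic map $\mathbb S^2\to N$ is constant.
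\end{defn}

For a non-constant map $u\in W^{1,2}(B_4;\R^m)$, with $Du$ extended by zero outside $B_4$, we set
\[
K=K(u):=1+\log\frac{\int_{B_4}|Du|^2\,dx}{\int_{B_3}|Du|^2\,dx},\qquad
\omega(x,r):=\bigg(\fint_{B_r(x)}|Du|^2\,dy\bigg)^{\frac12}.
\]
In the setting of Theorem \ref{thm:old} we have $K\leq1+\log(\Lambda^2/\lambda)$. We measure sets by their Hausdorff content $\cH^d_\infty(F):=\inf\{\sum_ir_i^d:F\subset\bigcup_iB_{r_i}(x_i)\}$. Our main result is the following Remez inequality.

\begin{thm}\label{thm:main}
Let $u$ be a non-constant admissible map with $\|u\|_{W^{1,2}(B_4)}\leq\Lambda$, and let $n-2<d\leq n$. There is a constant $C$, depending only on $n,d,\Lambda$ and the target, such that
\begin{equation}\label{eq:remez}
\omega(x_0,r)\leq\bigg(\frac{Cr^d}{\cH^d_\infty(F)}\bigg)^{CK}\sup_{F\setminus\Sigma(u)}|Du|
\end{equation}
for every ball $B_r(x_0)\subset B_3$ and every set $F\subset B_r(x_0)$ with $\cH^d_\infty(F)>0$.
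\end{thm}

\begin{cor}\label{cor:main}
In the setting of Theorem \ref{thm:main}, and with constants of the same dependence, the following hold.
\begin{enumerate}
\item[(i)] Let $\mu$ be a Borel measure with $\mu(B_s(x))\leq s^d$ for all balls. Then, for $\gamma=1/(CK)$,
\begin{equation}\label{eq:neg}
\int_{B_r(x_0)}|Du|^{-\gamma}\,d\mu\leq Cr^d\,\omega(x_0,r)^{-\gamma}\qquad\text{whenever }B_r(x_0)\subset B_3.
\end{equation}
\item[(ii)] Both $|Du|$ and $|Du|^2$ are $A_p$-weights in $B_3$ for $p=CK$, with $A_p$-constants at most $e^{CK}$. Moreover, $[\log|Du|]_{BMO(B_3)}\leq CK$.
\item[(iii)] If $F\subset B_3$ and $\cH^d_\infty(F)\geq\eta>0$ then, for some $\alpha\in(0,1)$ depending also on $\eta$,
\[
\|Du\|_{L^2(B_3)}\leq C\Big(\sup_{F\setminus\Sigma(u)}|Du|\Big)^\alpha\|Du\|_{L^2(B_4)}^{1-\alpha}.
\]
\end{enumerate}
\end{cor}

Part (ii), which uses only $d=n$, already contains Theorem \ref{thm:old}. If the rate at which the energy can decay is known, we obtain the exact range of exponents.

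\begin{thm}\label{thm:sharp}
In the setting of Theorem \ref{thm:main}, let $B_r(x_0)\subset B_3$ and suppose that, for some $k,c_0>0$,
\begin{equation}\label{eq:growth}
\omega(x,s)\geq c_0(s/r)^k\,\omega(x_0,r)\qquad\text{for all }x\in B_r(x_0),\ 0<s\leq r.
\end{equation}
Then \eqref{eq:neg} holds in this ball for every $0<\gamma<(d-n+2)/k$, with $C$ depending also on $K,k,c_0,\gamma$. In particular, if \eqref{eq:growth} holds for all balls in $B_3$, then $|Du|\in A_p$ for every $p>1+k/2$.
\end{thm}

\begin{rem}
These statements are optimal for every target of positive dimension, see Example \ref{ex:sharp}. One cannot take $d=n-2$, the exponent in \eqref{eq:remez} must grow linearly in $K$, and Theorem \ref{thm:sharp} fails for $p=1+k/2$.
\end{rem}

The next result shows that the geometric condition in Definition \ref{def:adm} is also optimal, and gives an estimate that survives without it.

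\begin{thm}\label{thm:stat}
Let $N$ be any smooth closed manifold.
\begin{enumerate}
\item[(i)] If there is a non-constant smooth harmonic map $\mathbb S^2\to N$, then the conclusions of Theorems \ref{thm:old} and \ref{thm:main} both fail in the class of smooth harmonic maps $B_4\to N$.
\item[(ii)] Let $u\colon B_4\to N$ be a stationary harmonic map with $\|u\|_{W^{1,2}(B_4)}\leq\Lambda$. Given $n-2<d\leq n$ and $\eta>0$, there is a set $Z$ with $\cH^d_\infty(Z)\leq\eta$ such that
\[
\sup_{B_3\setminus Z}|Du|\leq C\Big(\inf_{B_3\setminus Z}|Du|\Big)^\alpha,
\]
where $C,\alpha>0$ depend only on $n,d,\eta,\Lambda,N$.
\end{enumerate}
\end{thm}

Our estimates rest on a theorem about functions $v\in W^{2,2}_\loc(\Omega;\R^m)$ satisfying
\begin{equation}\label{eq:lin}
|\ddiv(aDv)|\leq\kappa|Dv|,\qquad a=a^T,\qquad\Theta^{-1}\Id\leq a\leq\Theta\,\Id,\qquad|Da|\leq\kappa
\end{equation}
a.e.\ in $\Omega$. Here the same Lipschitz matrix field $a$ acts on each component of $v$.

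\begin{thm}\label{thm:lin}
Let $v$ be a non-constant Lipschitz solution of \eqref{eq:lin} in $B_1$. Let $0<R<1$ and $n-2<d\leq n$, and set $K:=1+\log(\sup_{B_1}|Dv|/\sup_{B_R}|Dv|)$. There is $C=C(n,m,\Theta,\kappa,R,d)$ such that, for every $F\subset B_R$ with $\cH^d_\infty(F)>0$,
\begin{equation}\label{eq:linremez}
\sup_{B_R}|Dv|\leq\bigg(\frac{C}{\cH^d_\infty(F)}\bigg)^{CK}\sup_F|Dv|.
\end{equation}
Consequently, for some $\alpha\in(0,1)$ depending also on a lower bound for $\cH^d_\infty(F)$,
\begin{equation}\label{eq:LM}
\sup_{B_R}|Dv|\leq C\Big(\sup_F|Dv|\Big)^\alpha\Big(\sup_{B_1}|Dv|\Big)^{1-\alpha}.
\end{equation}
\end{thm}

For scalar solutions of $\ddiv(aDv)=0$, Logunov and Malinnikova \cite{LM} proved \eqref{eq:LM} when $d>n-1-c_n$, with $c_n>0$ small, and conjectured that $d>n-2$ suffices. The planar case was treated in \cite{Fo,Z}. Foster and Gallegos \cite{FG}, building on \cite{Ma}, proved the conjecture for harmonic functions. Their method uses analyticity, and they leave open the case of smooth coefficients. The recent sharp bound for critical sets in \cite{FGJW} also relies on analyticity. For Lipschitz coefficients, the volume estimates of Cheeger, Naber and Valtorta \cite{CNV,NV} do reach codimension two, but the constant $C^{K^2}$ in \cite{NV} is too large to give \eqref{eq:LM}. To our knowledge, Theorem \ref{thm:lin} is therefore new for $n\geq3$ even when $m=1$ and $a$ is smooth. We need to avoid analyticity, since constraint maps are in general no better than $C^{1,1}$.

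The new step is Proposition \ref{prop:split}. It says that the points where $|Dv|$ grows like a fixed power $s^\tau$ over a long range of scales lie near an $(n-2)$-plane, \emph{with constants independent of $\tau$}. As $\tau\to\infty$ the solutions have no useful limit, so we pass to the limit in $\tau^{-1}\log|Dv|$ instead. A Carleman estimate shows that this limit is a viscosity subsolution of a degenerate elliptic equation, for which we prove a Liouville theorem.

\medskip

The paper is arranged as follows. Section \ref{sec:prelims} fixes notation and lists the known results we use, and Section \ref{sec:freq} adapts the frequency function to \eqref{eq:lin}. We prove the splitting result in Section \ref{sec:split} and Theorem \ref{thm:lin} in Section \ref{sec:lin}. In Section \ref{sec:maps} we return to admissible maps and prove Theorems \ref{thm:main} and \ref{thm:sharp}. Section \ref{sec:stat} contains the proof of Theorem \ref{thm:stat}, and Section \ref{sec:probs} lists some remaining questions.

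\section{Notation and terminology}\label{sec:prelims}

Constants $c,C>0$ may change from line to line. They do not depend on $K$ unless we say so. Since $K\geq1$, they can be absorbed into factors $e^{\pm CK}$. Throughout, $\delta:=d-n+2\in(0,2]$.

We write $E(u,x,r):=r^{2-n}\int_{B_r(x)}|Du|^2\,dy$ and $u_{x,r}:=u(x+r\,\cdot)$. A weakly harmonic map is \emph{stationary} if it is also critical for variations of the domain. Admissibility is preserved by rescaling, and admissible maps have the following properties.
\begin{enumerate}
\item[(P1)] The function $r\mapsto E(u,x,r)$ is non-decreasing as long as $B_r(x)\subset\Omega$.
\item[(P2)] There are $\e_0,C>0$, depending on $n$ and the target, with the following property. If $B_{2r}(x)\subset\Omega$ and $E(u,x,2r)\leq\e_0$, then $u\in C^1\cap W^{2,2}(B_r(x))$, and in this ball $|Du|\leq C/r$ and $|\Delta u|\leq C|Du|^2$.
\item[(P3)] A sequence of admissible maps into a fixed target that is bounded in $W^{1,2}(\Omega)$ has a subsequence converging strongly in $W^{1,2}_\loc(\Omega)$ to a map satisfying (P1) and (P2).
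\end{enumerate}
For minimizers see \cite{SU,D,DF,Lu} and the summary in \cite[\S2]{FGKS1}. Stationary harmonic maps satisfy (P1) and (P2) for every target \cite{B}. They satisfy (P3) in the absence of harmonic two-spheres by Lin's theorem \cite{Lin}; see \cite{SaU} for $n=2$.

The singular set $\Sigma(u)$ consists of the points near which $u$ is not $C^1$. By (P2) it is relatively closed and $\cH^{n-2}$-null, so it does not disconnect any ball. For a minimizing constraint map, the distance from $u$ to the convex hull of $M^c$ is subharmonic \cite[Lemma 3.2]{FGKS1}, so $u$ is locally bounded in terms of its $L^2$-norm. Together with (P1), this shows that an admissible map with $\|u\|_{W^{1,2}(B_4)}\leq\Lambda$ satisfies, for every $x\in B_3$,
\begin{equation}\label{eq:morrey}
\int_{B_s(x)\cap B_4}|Du|^2\,dy\leq\Lambda^2\min\{s,1\}^{n-2}\quad(s>0),\qquad
\|u_{x,s}\|_{W^{1,2}(B_4)}\leq\Lambda'\quad(0<s\leq\tfrac18),
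\end{equation}
where $\Lambda'\geq\Lambda$ depends only on $n,\Lambda$ and the target.

\begin{rem}
We use nothing else about admissible maps. Thus our results also hold for stable stationary harmonic maps into targets without non-constant stable harmonic two-spheres, for which (P3) is due to Hsu \cite{Hsu}.
\end{rem}

We denote by $\cS(\Omega;\Theta,\kappa)$ the set of solutions of \eqref{eq:lin} in $\Omega$, and we put
\[
S(x,r):=\sup_{B_r(x)}|Dv|.
\]
Passing from $v$ to $v_{x,r}$ replaces $\kappa$ by $r\kappa$. By iterating the interior $W^{2,p}$-estimates \cite[Chapter 9]{GT}, we see that $v\in C^{1,3/4}_\loc$ and that
\begin{equation}\label{eq:int}
S(x,r)+r^{3/4}[Dv]_{C^{0,3/4}(B_r(x))}\leq C\bigg(\fint_{B_{2r}(x)}|Dv|^2\,dy\bigg)^{\frac12}
\end{equation}
whenever $B_{2r}(x)\subset\Omega$ and $r\leq1$, with $C=C(n,m,\Theta,\kappa)$.

\section{On the frequency function}\label{sec:freq}

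The next lemma is a form of the monotonicity formula of Garofalo and Lin \cite{GL}, applied to $v-v(x)$ as in \cite{CNV,NV}. We include the proof because we need it for vector-valued inequalities, with an error that is linear in the frequency.

\begin{lem}\label{lem:freq}
There are $r_0\in(0,1)$ and $C_0\geq1$, depending only on $n,m,\Theta,\kappa$, with the following property. Let $\Omega$ be connected and let $v\in\cS(\Omega;\Theta,\kappa)$ be non-constant. Then $Dv$ does not vanish identically in any ball. Moreover, for each $x\in\Omega$ there is a non-decreasing function $r\mapsto\sN(x,r)\geq0$, defined for $r\leq r_0$ with $B_{4\Theta r}(x)\Subset\Omega$, such that
\begin{gather}
\bigg|\log\frac{S(x,r)}{S(x,s)}-\int_s^r\sN(x,t)\,\frac{dt}t\bigg|\leq C_0\big(1+\sN(x,r)\big)\qquad\text{for }0<s\leq r,\label{eq:freq1}\\
\sN(x,r)\leq C_0\bigg(1+\log\frac{S(x,4\Theta r)}{S(x,r)}\bigg).\label{eq:freq2}
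\end{gather}
\end{lem}

\begin{proof}
We compose $v$ with $y\mapsto x+a(x)^{1/2}y$ and subtract a constant, so that $a(0)=\Id$ and $v(0)=0$. The symbol $S(x,r)$ will still refer to the original variables. Put
\[
f:=\ddiv(aDv),\qquad g:=aDv:Dv,\qquad\nu:=y/|y|,\qquad\zeta:=a\nu\cdot\nu,\qquad\partial_av:=(a\nu\cdot D)v,
\]
and define
\begin{align*}
H(r)&:=r^{1-n}\int_{\partial B_r}\zeta|v|^2,&
I(r)&:=r^{2-n}\int_{\partial B_r}v\cdot\partial_av=r^{2-n}\int_{B_r}(g+v\cdot f),\\
G(r)&:=r^{2-n}\int_{B_r}g,&
J(r)&:=r^{3-n}\int_{\partial B_r}\zeta^{-1}|\partial_av|^2.
\end{align*}
By \eqref{eq:int} we have $|v|^2\leq CG(r)$ in $B_{r/2}$. The Poincar\'e and trace inequalities then give $H+r^{-n}\int_{B_r}|v|^2\leq CG$, whence $I=(1+O(r))G$. For small $r$ it follows that
\begin{equation}\label{eq:HGI}
cH\leq G\leq2I\leq2\sqrt{HJ},\qquad\text{and so}\qquad G\leq CJ.
\end{equation}
Differentiating $H=r^{-n}\int_{B_r}\ddiv(|v|^2ay)$, we obtain
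\begin{equation}\label{eq:H}
rH'=2I+O(r)H.
\end{equation}
The vector field $X:=ay/\zeta$ satisfies $X\cdot\nu=|y|$ and $DX=\Id+O(|y|)$. Since $|f|\leq C|Dv|$, we have the Rellich identity
\[
\ddiv\Big(gX-2\sum_i(X\cdot Dv^i)\,aDv^i\Big)=\big(n-2+O(|y|)\big)g,
\]
which integrates to $r^{3-n}\int_{\partial B_r}g=2J+(n-2+O(r))G$. Using \eqref{eq:HGI}, we deduce that
\[
rI'=2J+O(r)G+r^{3-n}\int_{\partial B_r}v\cdot f\geq2J-Cr\sqrt{HJ}.
\]
On the interval where $G>0$, \eqref{eq:HGI} shows that $H>0$ and that $q:=\sqrt{J/H}\geq p:=I/H\geq c$. Hence, for small $r$,
\[
rp'\geq(2q^2-Crq)-2p^2-Crp\geq-2Crp,
\]
because $t\mapsto2t^2-Crt$ is increasing for $t\geq c$. Thus $P(r):=e^{2Cr}p(r)\geq c$ is non-decreasing, and \eqref{eq:H} becomes
\begin{equation}\label{eq:logH}
r(\log H)'=2P(r)(1+O(r)).
\end{equation}
In particular, if $G$ is positive at some small radius then $H$, and hence $G$, is positive at all smaller radii. So the interior of $\{Dv=0\}$ is relatively closed in $\Omega$, and it must be empty.

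Let $b:=2\sqrt\Theta$. From $v(0)=0$, \eqref{eq:int} and \eqref{eq:HGI} we get
\begin{equation}\label{eq:HS}
cH(r/\sqrt\Theta)\leq r^2S(x,r)^2\leq CP(br)H(br).
\end{equation}
By \eqref{eq:logH}, this gives $|\log(r^2S(x,r)^2)-\log H(br)|\leq CP(br)$. Integrating \eqref{eq:logH}, we obtain \eqref{eq:freq1} with $\sN(x,r):=P(br)-1$. Since $S(x,s)\leq S(x,r)$, letting $s\to0$ in \eqref{eq:freq1} shows that $\sN\geq0$. Finally, \eqref{eq:logH} and \eqref{eq:HS} yield
\[
P(br)\leq C\log\frac{H(2br)}{H(br)}\leq C\log\big(CP(br)\big)+C\log\frac{S(x,4\Theta r)}{S(x,r)},
\]
which implies \eqref{eq:freq2}.
\end{proof}

The usual chain of balls now bounds the frequency at every point.

\begin{cor}\label{cor:chain}
Let $v,R,K$ be as in Theorem \ref{thm:lin} and let $r_1:=\min\{r_0,\frac{1-R}{8\Theta}\}$. There is $C_1=C_1(n,m,\Theta,\kappa,R)\geq1$ such that, for $x\in\overline{B_R}$ and $0<s\leq r_1/2$,
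\[
\sN(x,r_1)\leq C_1K,\qquad S(x,r_1)\geq e^{-C_1K}\sup_{B_1}|Dv|,\qquad S(x,2s)\leq e^{C_1K}S(x,s).
\]
\end{cor}

\begin{proof}
Normalize $\sup_{B_1}|Dv|=1$ and let $\ell(x,r):=1-\log S(x,r)$. By \eqref{eq:freq2}, $\sN(x,r_1)\leq C_0\ell(x,r_1)$. Hence \eqref{eq:freq1} gives
\[
\ell(x,r_1/2)\leq C\ell(x,r_1)\leq C\ell(x',r_1/2)\qquad\text{if }x,x'\in\overline{B_R},\ |x-x'|\leq r_1/2.
\]
At a maximum point of $|Dv|$ in $\overline{B_R}$ we have $\ell\leq K$. After a bounded number of steps we obtain $\ell(\cdot,r_1)\leq CK$ in $\overline{B_R}$. This proves the first two bounds, and the third follows from \eqref{eq:freq1}.
\end{proof}

\section{Carleman estimates and cone splitting}\label{sec:split}

For a smooth function $\psi$, at points where $D\psi\neq0$, we define
\[
\cP\psi:=D^2\psi(e,e)+\max_{\xi\perp e,\ |\xi|=1}D^2\psi(\xi,\xi),\qquad e:=\frac{D\psi}{|D\psi|}.
\]
Thus $\cP\psi$ is the largest trace of $D^2\psi$ on a two-plane containing $D\psi$.

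\begin{defn}
An upper semicontinuous function $\phi\colon\R^n\to[-\infty,\infty)$ is a \emph{$\cP$-subsolution} if $\cP\psi(y_0)\geq0$ whenever $\psi$ is smooth near $y_0$, $D\psi(y_0)\neq0$, and $\phi-\psi$ has a finite local maximum at $y_0$.
\end{defn}

This notion is invariant under isometries, dilations and addition of constants. The inequality $\cP\psi<0$ is H\"ormander's condition for the Carleman weight $-\psi$, and the next estimate is classical \cite[Chapter VIII]{Ho}. We give the proof in order to record its uniformity in $a$.

\begin{lem}\label{lem:carleman}
Let $\psi$ be smooth near $y_0$, with $D\psi(y_0)\neq0$ and $\cP\psi(y_0)<0$. There are $\sigma,C>0$ such that
\[
\tau\int e^{-2\tau\psi}|Df|^2\,dy\leq C\int e^{-2\tau\psi}|\ddiv(aDf)|^2\,dy
\]
for all $\tau\geq C$, all $f\in W^{2,2}$ with compact support in $B_\sigma(y_0)$, and all symmetric Lipschitz $a$ with $|a-\Id|+|Da|\leq\sigma$ in $B_\sigma(y_0)$.
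\end{lem}

\begin{proof}
We may assume that $e:=D\psi(y_0)$ is a unit vector. Let $Q:=D^2\psi(y_0)$, and fix $\lambda$ such that $Q(\xi,\xi)<\lambda<-Q(e,e)$ for all unit vectors $\xi\perp e$. Put $w:=e^{-\tau\psi}f$, $X:=aD\psi$, $q:=X\cdot D\psi$, $b:=\frac12\tr Q-\lambda$, and
\[
T_1w:=\ddiv(aDw)+\tau^2qw,\qquad T_2w:=X\cdot Dw+bw,\qquad W:=\int\big(|Dw|^2+\tau^2w^2\big).
\]
Then
\begin{equation}\label{eq:conj}
e^{-\tau\psi}\ddiv(aDf)=T_1w+2\tau T_2w+\tau(\ddiv X-2b)w.
\end{equation}
Integration by parts gives
\begin{align*}
\int T_1w\,T_2w={}&\int\Big(\tfrac12\ddiv(a_{\alpha\beta}X)-ba_{\alpha\beta}-a_{\alpha\gamma}D_\gamma X^\beta\Big)D_\alpha wD_\beta w\\
&+\tau^2\int\Big(bq-\tfrac12\ddiv(qX)\Big)w^2.
\end{align*}
Up to errors $O(\sigma)$, the two brackets equal $(\lambda\Id-Q)_{\alpha\beta}$ and $-\lambda-Q(e,e)$. The first is positive definite on $e^\perp$ and the second is positive. Since $|e\cdot Dw|\leq|T_2w|+C\sigma|Dw|+C|w|$, for small $\sigma$ and large $\tau$ we obtain
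\[
\int T_1w\,T_2w\geq2cW-C\int(e\cdot Dw)^2\geq cW-C\int(T_2w)^2.
\]
Therefore $\int(T_1w+2\tau T_2w)^2\geq4\tau\int T_1w\,T_2w+4\tau^2\int(T_2w)^2\geq4c\tau W$ for large $\tau$. The last term in \eqref{eq:conj} and $e^{-\tau\psi}Df$ both have squared $L^2$-norm at most $CW$, so the lemma follows.
\end{proof}

We now take a half-relaxed limit, in the sense of Barles and Perthame \cite{BP}.

\begin{lem}\label{lem:limit}
Let $v_j\in\cS(B_{R_j};\Theta,\kappa_j)$ have coefficients $a_j$, where $R_j\to\infty$, $\kappa_j\to0$ and $a_j(0)\to\Id$. Let $\tau_j\to\infty$, and suppose that $\tau_j^{-1}\log|Dv_j|$ is locally uniformly bounded above. Then
\begin{equation}\label{eq:phi}
\phi(y):=\sup\Big\{\limsup_{j\to\infty}\tau_j^{-1}\log|Dv_j(y_j)|:\ y_j\to y\Big\}
\end{equation}
is a $\cP$-subsolution.
\end{lem}

\begin{proof}
A diagonal argument shows that $\phi$ is upper semicontinuous and that the supremum is attained. Suppose that $\phi\leq\psi$ near $y_0$, with equality at $y_0$, while $D\psi(y_0)\neq0$ and $\cP\psi(y_0)<0$. Let $\sigma$ be given by Lemma \ref{lem:carleman} for $\tilde\psi:=\psi+|y-y_0|^4$, and let $e$ be the direction of $D\psi(y_0)$.

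Choose $t\in(0,\sigma)$ so small that $\phi\leq\psi$ in $\overline{B_{2t}(y_0)}$ and that $\psi$ increases along every segment from $y_0-2te$ to a point of $B_t(y_0)$. By \eqref{eq:phi} and compactness, $|Dv_j|\leq e^{\tau_j(\psi+o(1))}$ uniformly in $\overline{B_{2t}(y_0)}$. We subtract a constant so that $v_j(y_0-2te)=0$. Integrating along the segments, we get
\[
|v_j|+|Dv_j|\leq e^{\tau_j(\psi+o(1))}\quad\text{in }B_t(y_0).
\]
Take $\chi\in C_c^\infty(B_t(y_0))$ with $\chi=1$ in $B_{t/2}(y_0)$. For large $j$ we may apply Lemma \ref{lem:carleman} to the components of $\chi v_j$. By \eqref{eq:lin}, the contribution of $B_{t/2}(y_0)$ to the right-hand side can be absorbed, and we are left with
\begin{equation}\label{eq:small}
\int_{B_{t/2}(y_0)}e^{-2\tau_j\tilde\psi}|Dv_j|^2\,dy\leq e^{-2\tau_j((t/2)^4-o(1))}.
\end{equation}
On the other hand, along a subsequence there are $y_j\to y_0$ with $|Dv_j(y_j)|=e^{\tau_j(\psi(y_0)+o(1))}$. By \eqref{eq:int}, the ball $B_{1/\tau_j}(y_j)$ alone contributes at least $e^{-o(\tau_j)}$ to the integral in \eqref{eq:small}. This is a contradiction.
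\end{proof}

For a $\cP$-subsolution $\phi$ we write $\Phi(x,s):=\max_{\overline{B_s(x)}}\phi$. The model for the following Liouville theorem is $\phi(y)=\log|y_1+iy_2|$. The idea of looking at the barycenter comes from Logunov's simplex lemma \cite{Lo}, which concerns $n+1$ points. Here we have only $n$.

\begin{lem}\label{lem:liouville}
Let $\phi$ be a $\cP$-subsolution and let $x^0,\dots,x^{n-1}\in\R^n$. If $\Phi(x^i,s)-\log s$ is bounded on $(0,\infty)$ for each $i$, then these points are affinely dependent.
\end{lem}

\begin{proof}
We first claim that $\Phi(x,s)$ is a convex function of $\log s$ on the interval where it is finite. Given $s_1<s_2$ in this interval, let $\gamma\log s+b$ agree with $\Phi(x,s)$ at $s_1$ and $s_2$, so that $\gamma\geq0$. For $\e>0$, the function $\psi(y):=\gamma\log|y-x|-\e|y-x|^{-1}$ has non-zero gradient and $\cP\psi=-\e|y-x|^{-3}<0$. Hence the maximum of $\phi-\psi$ over $\{s_1\leq|y-x|\leq s_2\}$ is attained on the boundary. Letting $\e\to0$ gives $\Phi(x,s)\leq\gamma\log s+b$ on $[s_1,s_2]$, as claimed.

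A bounded convex function on $\R$ is constant, so $\Phi(x^i,s)=\log s+b_i$. We normalize $b_0=0$. Since $\Phi(x,s)\leq\Phi(x',s+|x-x'|)$ for all $x,x'$, we have $\Phi(x,s)-\log s\to0$ as $s\to\infty$, for every $x$. Thus all the $b_i$ vanish and, by convexity,
\begin{equation}\label{eq:Phi}
\phi(y)\leq\min_i\log|y-x^i|,\qquad\Phi(x,s)\geq\log s\quad\text{for every $x$ and all large $s$}.
\end{equation}

Suppose that the points are affinely independent. Choose coordinates $y=(y',y_n)$ in which they span $\{y_n=0\}$ and have barycenter $0$. Then $\max_ix^i\cdot y\geq c|y'|$, and so
\begin{equation}\label{eq:ridge}
e^{2\phi(y)}\leq|y|^2-2c|y'|+C.
\end{equation}
For large $R$ let $\phi_R(z):=\phi(Rz)-\log R$. By \eqref{eq:Phi} there is $z_R\in\overline{B_1}$ with $\phi_R(z_R)\geq0$, and \eqref{eq:ridge} forces $|z_R|\to1$ and $z_R'\to0$. After a reflection we may assume that $z_R\to e_n$ along a sequence $R\to\infty$. In $U:=\overline{B_{1/2}(e_n)}$, \eqref{eq:ridge} gives
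\[
\phi_R(z)\leq\log|z|-cR^{-1}|z'|+CR^{-2}.
\]
We test with a perturbation of $\log|z|$ whose size lies between $R^{-2}$ and $R^{-1}$:
\[
\psi_R(z):=\log|z|+\e g(z),\qquad g(z):=(z_n-1)^2-2|z'|^2,\qquad\e:=R^{-3/2}.
\]
For large $R$ we have
\[
\e^{-1}(\phi_R-\psi_R)\leq CR^{-1/2}-|z-e_n|^2\quad\text{in }U,\qquad\e^{-1}(\phi_R-\psi_R)(z_R)\geq-g(z_R)\to0.
\]
Thus $\phi_R-\psi_R$ attains its maximum over $U$ at points $z_R^*\to e_n$, and therefore $\cP\psi_R(z_R^*)\geq0$.

At $z=z_R^*$, the direction $e$ of $D\psi_R$ satisfies $|e-\nu|\leq C\e$, where $\nu:=z/|z|$. Hence the trace of $D^2\log|z|=|z|^{-2}(\Id-2\nu\otimes\nu)$ on any two-plane containing $e$ is at most $2|z|^{-2}(1-(e\cdot\nu)^2)\leq C\e^2$. Since $e\to e_n$, the trace of $D^2g$ on these planes converges uniformly to $2-4=-2$. We conclude that $\cP\psi_R(z_R^*)\leq C\e^2-\e<0$ for large $R$, a contradiction.
\end{proof}

We can now prove the splitting result. For bounded $\tau$ it is the usual cone splitting principle, cf.\ \cite{CNV}. What matters here is that $\eta$ does not depend on $\tau$.

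\begin{prop}\label{prop:split}
Given $L\geq1$ and $\rho\in(0,1)$, there is $\eta=\eta(n,m,\Theta,L,\rho)\in(0,\frac13)$ with the following property. Let $v\in\cS(B_{2/\eta};\Theta,\eta)$ be non-constant and let $\tau\geq\frac12$. Then the set of $x\in B_1$ such that
\begin{equation}\label{eq:pinch}
\bigg|\log\frac{S(x,s)}{S(x,1)}-\tau\log s\bigg|\leq L\tau\qquad\text{for all }s\in[\eta,1/\eta]
\end{equation}
lies within distance $\rho$ of an affine $(n-2)$-plane.
\end{prop}

\begin{proof}
Suppose that the statement fails for $v_j,\tau_j$ and $\eta_j\to0$. We can then choose points $x_j^0,\dots,x_j^{n-1}\in B_1$ satisfying \eqref{eq:pinch}, each at distance at least $\rho$ from the affine span of the previous ones. Along a subsequence they converge to affinely independent points $x^0,\dots,x^{n-1}$.

Normalize $S_j(x_j^0,1)=1$, where $S_j$ refers to $v_j$. Since $B_1(x_j^i)\subset B_3(x_j^{l})$ for all $i,l$, there is a constant $L'$ such that, for each $s>0$,
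\begin{equation}\label{eq:pinch2}
|\log S_j(x_j^i,s)-\tau_j\log s|\leq L'\tau_j\qquad\text{for all $i$ and all large $j$}.
\end{equation}
After passing to a subsequence and making one fixed linear change of variables, we may assume that $a_j(0)\to\Id$. This preserves affine independence, and it preserves \eqref{eq:pinch2} with a larger $L'$.

If $\tau_j\to\infty$ along a subsequence, then the function $\phi$ in \eqref{eq:phi} is a $\cP$-subsolution by Lemma \ref{lem:limit}. By \eqref{eq:pinch2} it satisfies $|\Phi(x^i,s)-\log s|\leq L'$ for all $i$ and $s$. This contradicts Lemma \ref{lem:liouville}.

Otherwise we may assume that $\tau_j\to\tau\in[\frac12,\infty)$. By \eqref{eq:int}, a subsequence of $Dv_j$ converges locally uniformly to $Dh$, where $h$ is harmonic in $\R^n$ and $cs^\tau\leq\sup_{B_s(x^i)}|Dh|\leq Cs^\tau$ for all $s>0$. So $Dh$ is a non-zero polynomial, homogeneous of degree $\tau$ about each $x^i$. By Euler's identity, the Hessian of each component of $h$ annihilates the $n-1$ independent vectors $x^i-x^0$. Being symmetric and trace-free, it vanishes. Thus $Dh$ is constant, which contradicts $\tau>0$.
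\end{proof}

\section{Unique continuation property for elliptic inequalities}\label{sec:lin}

In this section $v,R,K$ are as in Theorem \ref{thm:lin}, and constants may depend on $n,m,\Theta,\kappa,R$. We take $r_1$ and $C_1$ from Corollary \ref{cor:chain} and put $K_1:=C_1K$.

We first count the points of high frequency. The division into good and bad scales is that of quantitative stratification \cite{CN,CNV}. Thanks to Proposition \ref{prop:split}, a scale is bad only when the frequency drops by a definite \emph{factor}, which leads to a polynomial bound.

\begin{lem}\label{lem:count}
For every $\e>0$ there is $C_2$ such that, if $0<s\leq r_1$ and $\frac12\leq\tau\leq K_1$, then the set $Y:=\{x\in B_R:\sN(x,s)\geq\tau\}$ can be covered by at most $C_2(K_1/\tau)^{C_2}s^{2-n-\e}$ balls of radius $s$.
\end{lem}

\begin{proof}
There is $C_n$ such that, for $\rho\in(0,1)$, any subset of $B_1$ is covered by $C_n\rho^{-n}$ balls of radius $\rho$ centered in it, and by $C_n\rho^{2-n}$ such balls if it lies within distance $\rho$ of an $(n-2)$-plane. Fix $\rho$ with $2C_n\leq\rho^{-\e}$. Let $\eta$ be given by Proposition \ref{prop:split} for this $\rho$ and $L:=3C_0+1$. Put $h:=1/\log(1/\eta)$, and fix an integer $p$ with $(1+\kappa)\rho^p\leq\eta$.

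Let $s_i:=\rho^ir_1$, and define $k$ by $s_{k+1}<s\leq s_k$. To each $x\in Y$ we attach the labels
\[
\ell_i(x):=\Big\lfloor h^{-1}\log\frac{K_1}{\sN(x,s_i)}\Big\rfloor,\qquad i=0,\dots,k.
\]
They form a non-decreasing sequence in $\{0,\dots,l\}$, where $l:=\lfloor h^{-1}\log(K_1/\tau)\rfloor$. There are at most $2^{k+l+1}$ such sequences. Fix one, and let $Y'\subset Y$ be the set of points that carry it. Call $i\in\{0,\dots,k-1\}$ \emph{good} if $p\leq i\leq k-p$ and $\ell_{i-p}=\ell_{i+p}$. At most $2p(l+1)$ indices are not good.

Let $i$ be good and put $\tau':=K_1e^{-h\ell_i}\geq\frac12$. For all $x\in Y'$ and $t\in[\eta,1/\eta]$ we have $(1-h)\tau'\leq\sN(x,ts_i)\leq\tau'$. Hence, by \eqref{eq:freq1},
\[
\bigg|\log\frac{S(x,ts_i)}{S(x,s_i)}-\tau'\log t\bigg|\leq C_0(1+\tau')+h\tau'\log\frac1\eta\leq L\tau'.
\]
For $z\in Y'$, our choice of $p$ ensures that $v_{z,s_i}\in\cS(B_{2/\eta};\Theta,\eta)$. By Proposition \ref{prop:split}, $Y'\cap B_{s_i}(z)$ is covered by $C_n\rho^{2-n}$ balls of radius $s_{i+1}$ centered in $Y'$. If $i$ is not good, $C_n\rho^{-n}$ such balls suffice.

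We start from a cover of $Y'$ by $C$ balls of radius $r_1$, refine it $k$ times, and sum over all sequences of labels. The resulting cover of $Y$ consists of at most
\[
C\,2^{k+l+1}(C_n\rho^{2-n})^k\rho^{-4p(l+1)}\leq C^{l+1}\rho^{(2-n-\e)k}
\]
balls of radius $s_k$. Since $s\leq s_k<s/\rho$ and $l\leq h^{-1}\log(K_1/\tau)$, the lemma follows.
\end{proof}

Outside a small set, the frequency therefore decays geometrically below any given scale. This yields a lower bound for the gradient.

\begin{prop}\label{prop:cartan}
Let $0<\beta<\delta$. There is $C$, depending also on $d$ and $\beta$, such that
\[
\cH^d_\infty\big(\{x\in B_R:|Dv(x)|<e^{-CK}S(x,s)\}\big)\leq Cs^\beta\qquad\text{for }0<s\leq1-R.
\]
\end{prop}

\begin{proof}
We may assume that $s\leq r_1$, since otherwise the bound is trivial for large $C$. Let $C_2$ be given by Lemma \ref{lem:count} with $\e:=\delta-\beta$, and put $\sigma:=\beta/(2C_2)$. Define
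\[
Z:=\bigcup_{k\geq0}\big\{x\in B_R:\sN(x,2^{-k}s)\geq\max\{\tfrac12,2^{-\sigma k}K_1\}\big\}.
\]
Lemma \ref{lem:count} gives $\cH^d_\infty(Z)\leq\sum_kC_22^{\beta k/2}(2^{-k}s)^\beta\leq Cs^\beta$.

Let $x\in B_R\setminus Z$ and $0<\theta\leq\frac12$. By monotonicity, $\int_{\theta s}^s\sN(x,t)\frac{dt}t\leq\frac12\log\frac1\theta+CK$. Combining \eqref{eq:freq1} with \eqref{eq:int}, we find a constant $C_3\geq1$ such that
\[
e^{-C_3K}\theta^{1/2}S(x,s)\leq S(x,\theta s)\leq|Dv(x)|+C_3\theta^{3/4}S(x,s).
\]
The choice $\theta^{1/4}=e^{-C_3K}/(2C_3)$ gives $|Dv(x)|\geq e^{-CK}S(x,s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
Take $\beta=\delta/2$ and $s=c\,\cH^d_\infty(F)^{1/\beta}$, with $c$ so small that $s\leq r_1$ and that the set in Proposition \ref{prop:cartan} has smaller content than $F$. For a point $x\in F$ outside this set, Corollary \ref{cor:chain} gives
\[
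|Dv(x)|\geq e^{-CK}S(x,s)\geq(s/2)^{CK}\sup_{B_1}|Dv|.
\]
This proves \eqref{eq:linremez}. Now bound the factor in \eqref{eq:linremez} by $e^{AK}$, where $A>0$ depends on the lower bound for $\cH^d_\infty(F)$. Inserting the definition of $K$, we obtain \eqref{eq:LM} with $\alpha=1/(1+A)$.
\end{proof}

\section{Unique continuation across singularities and $A_p$-weights}\label{sec:maps}

In this section constants may depend on $n,\Lambda$ and the target, and $S(x,r)$ denotes the supremum over $B_r(x)$ of the gradient of the map at hand. We begin with a doubling estimate. The compactness argument and the use of a critical scale are taken from \cite{FGKS1,FGKS2}. The linear dependence on $K$ holds because a map with large $K$ has small energy, and is therefore regular.

\begin{lem}\label{lem:spread}
Given $\Lambda,\eta>0$ and $\theta\in(0,1)$, there is $\lambda>0$ with the following property. If $u$ is admissible, $\|u\|_{W^{1,2}(B_4)}\leq\Lambda$, and $\int_{B_\theta(z)}|Du|^2\,dx\leq\lambda$ for some $z\in B_3$, then $\int_{B_{4-\theta}}|Du|^2\,dx\leq\eta$.
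\end{lem}

\begin{proof}
Otherwise (P3) produces a non-constant map $u$ that satisfies (P2) and is constant in a ball. Locally in the connected set $B_4\setminus\Sigma(u)$, this map solves an inequality of the form \eqref{eq:lin}. By Lemma \ref{lem:freq} we get $Du=0$ in $B_4\setminus\Sigma(u)$, a contradiction.
\end{proof}

\begin{lem}\label{lem:doubling}
Let $u$ be as in Theorem \ref{thm:main}. Then
\begin{equation}\label{eq:doubling}
\omega(x,2s)\leq e^{CK}\omega(x,s)\qquad\text{for all }x\in B_3,\ s>0.
\end{equation}
\end{lem}

\begin{proof}
Let $\Lambda'$ be as in \eqref{eq:morrey}. By Lemma \ref{lem:spread} there is $\lambda_0>0$ such that every admissible map $w$ with
\begin{equation}\label{eq:low}
\|w\|_{W^{1,2}(B_4)}\leq\Lambda',\qquad0<\int_{B_3}|Dw|^2\,dx\leq\lambda_0
\end{equation}
satisfies $E(w,x,\frac18)\leq\e_0$ for all $x\in B_{15/4}$. We first prove \eqref{eq:doubling} for such a map, with $K=K(w)$.

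By (P2) we have $w\in\cS(B_{15/4};1,C)$, and \eqref{eq:int} gives $\sup_{B_{7/2}}|Dw|\leq e^{CK}\sup_{B_3}|Dw|$. We apply Corollary \ref{cor:chain} to $w_{0,7/2}$ with $R=\frac67$. Together with \eqref{eq:int}, it yields a fixed radius $r_2>0$ such that, for $x\in B_3$ and $s\leq r_2$,
\[
\omega(x,2s)\leq S(x,2s)\leq e^{CK}S(x,s/2)\leq e^{CK}\omega(x,s).
\]
It also yields $\omega(x,r_2)\geq e^{-CK}\sup_{B_3}|Dw|\geq e^{-CK}\|Dw\|_{L^2(B_4)}$, which takes care of $s\geq r_2$.

It remains to treat the case $\int_{B_3}|Du|^2\,dx>\lambda_0$. Fix $x\in B_3$ and consider
\[
e(s):=\int_{B_3}|Du_{x,s}|^2\,dy=3^{n-2}E(u,x,3s),\qquad0<s\leq\tfrac18.
\]
This function is continuous and non-decreasing. By Lemma \ref{lem:spread}, $e(\frac18)\geq\lambda_1$ for a fixed $\lambda_1\in(0,\lambda_0]$. If $e>\lambda_1$ everywhere, put $r_x:=0$. Otherwise choose $r_x$ with $e(r_x)=\lambda_1$. In that case $w=u_{x,r_x}$ satisfies \eqref{eq:low} and $K(w)\leq C$. The first part of the proof then gives $\omega(x,2s)\leq C\omega(x,s)$ for $s\leq2r_x$, and in particular $E(u,x,2r_x)\geq c$.

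In both cases, (P1) shows that $\int_{B_s(x)\cap B_4}|Du|^2\,dy\geq c\min\{s,1\}^{n-2}$ for $s>2r_x$. Comparing this with \eqref{eq:morrey}, we obtain \eqref{eq:doubling} for these radii too.
\end{proof}

We next extend Proposition \ref{prop:cartan} across the singular set. The point is that the energy can only concentrate on a set of codimension two, which matches the linear estimate.

\begin{prop}\label{prop:maps}
Let $u$ be as in Theorem \ref{thm:main} and let $0<\beta<\delta$. For every ball $B=B_r(x_0)\subset B_3$ and every $0<s\leq r$ there is a set $Z\supset B\cap\Sigma(u)$ such that
\[
\cH^d_\infty(Z)\leq C(s/r)^\beta r^d,\qquad|Du(x)|\geq e^{-CK}\omega(x,s)\quad\text{for all }x\in B\setminus Z.
\]
Here $C\geq1$ depends also on $d$ and $\beta$.
\end{prop}

\begin{proof}
Let $t_k:=2^{-k}r/100$. For $k\geq0$, let $G_k$ be the set of $x\in B$ for which $k$ is the first index with $E(u,x,8t_k)\leq\e_0$. These sets cover $B\setminus\Sigma(u)$. Choose a maximal $t_k$-separated set $P_k\subset G_k$, so that the balls $B_{t_k}(z)$, $z\in P_k$, cover $G_k$. We claim that
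\begin{equation}\label{eq:Pk}
\#P_k\leq C(r/t_k)^{n-2}.
\end{equation}
This is clear for $k=0$. For $k\geq1$, the balls $B_{16t_k}(z)$ have bounded overlap, lie in $B_{2r}(x_0)\cap B_4$, and each carries energy at least $\e_0t_k^{n-2}$. So \eqref{eq:Pk} follows from \eqref{eq:morrey}.

Let $z\in P_k$. By (P2) we have $u_{z,2t_k}\in\cS(B_2;1,C)$. Moreover, \eqref{eq:int} and Lemma \ref{lem:doubling} give
\[
S(z,2t_k)\leq C\omega(z,4t_k)\leq e^{CK}S(z,t_k).
\]
If $t_k\geq s$, we apply Proposition \ref{prop:cartan} to $u_{z,2t_k}$ with $R=\frac12$. We obtain a set $Z_{k,z}$ of content at most $C(s/t_k)^\beta t_k^d$ such that
\[
|Du(x)|\geq e^{-CK}S(x,s)\geq e^{-CK}\omega(x,s)\qquad\text{for }x\in B_{t_k}(z)\setminus Z_{k,z}.
\]
If $t_k<s$, we simply put $Z_{k,z}:=B_{t_k}(z)$, which obeys the same bound on the content.

Let $Z$ be the union of $B\cap\Sigma(u)$ and all the sets $Z_{k,z}$. Since $\cH^d_\infty(\Sigma(u))=0$, \eqref{eq:Pk} yields
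\[
\cH^d_\infty(Z)\leq Cr^{n-2}s^\beta\sum_{k\geq0}t_k^{\delta-\beta}\leq C(s/r)^\beta r^d.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply Proposition \ref{prop:maps} with $\beta=\delta/2$ and with $s$ defined by $C(s/r)^\beta r^d=\frac12\cH^d_\infty(F)$. Note that $s\leq r$, since $\cH^d_\infty(F)\leq r^d$. There is a point $x\in F\setminus Z$, and iterating Lemma \ref{lem:doubling} we get
\[
\omega(x_0,r)\leq2^{n/2}\omega(x,2r)\leq(4r/s)^{CK}\omega(x,s)\leq(4r/s)^{CK}e^{CK}|Du(x)|.
\]
By the choice of $s$, this is \eqref{eq:remez}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Write $B=B_r(x_0)$ and $\omega=\omega(x_0,r)$. Let $\gamma:=1/(2CK)$, with $C$ as in \eqref{eq:remez}. Applying \eqref{eq:remez} to $F_t:=\{x\in B\setminus\Sigma(u):(\omega/|Du|)^\gamma>t\}$, we find
\[
\mu(F_t)\leq\cH^d_\infty(F_t)\leq Cr^dt^{-2}.
\]
Since $\mu(B)\leq r^d$ and $\mu(\Sigma(u))=0$, integration in $t$ gives (i).

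If $d=n$ and $\mu$ is normalized Lebesgue measure, (i) reads $\omega\,(\fint_B|Du|^{-\gamma})^{1/\gamma}\leq e^{CK}$. This is the $A_{1+2/\gamma}$ condition for $|Du|^2$, and it implies the $A_{1+1/\gamma}$ condition for $|Du|$. The $BMO$ bound follows by averaging $|\log t|\leq t+\gamma^{-1}t^{-\gamma}$ with $t=|Du|/\omega$. This proves (ii).

Finally, \eqref{eq:remez} in the ball $B_3$ gives $\|Du\|_{L^2(B_3)}\leq e^{AK}\sup_{F\setminus\Sigma(u)}|Du|$, with $A$ depending on $\eta$. By the definition of $K$, this is (iii) with $\alpha=1/(1+2A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Fix $\beta\in(\gamma k,\delta)$. For $t\in(0,1]$, Proposition \ref{prop:maps} with $s=tr$ and \eqref{eq:growth} give
\[
\mu\big(\{x\in B_r(x_0):|Du(x)|<c_0e^{-CK}t^k\omega(x_0,r)\}\big)\leq Ct^\beta r^d.
\]
Summing over $t=2^{-j}$, we obtain \eqref{eq:neg}, because $\sum_j2^{j(\gamma k-\beta)}<\infty$. The last assertion is the case $d=n$ and $\gamma=1/(p-1)$.
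\end{proof}

\begin{ex}\label{ex:sharp}
Let $\Gamma\colon[0,2l]\to N$ be a unit-speed shortest geodesic, or a unit-speed segment in $M$. For an integer $k\geq1$ let $h:=l+\e\operatorname{Re}(x_1+ix_2)^{k+1}$, with $\e>0$ so small that $0\leq h\leq2l$ and $|Dh|\leq1$ in $B_4$. The map $u:=\Gamma\circ h$ is minimizing. Indeed, for any competitor $w$, the distance from $w$ to $\Gamma(0)$ (intrinsic in $N$, Euclidean in $\overline M$) has the boundary values of $h$ and has gradient at most $|Dw|$.

Here $\Lambda$ can be taken independent of $k$, while
\[
|Du|=\e(k+1)|x_1+ix_2|^k,\qquad K=1+(n+2k)\log\tfrac43.
\]
Since $Du$ vanishes on an $(n-2)$-plane, \eqref{eq:remez} fails for $d=n-2$. The set $F=B_1\cap\{|x_1+ix_2|<t\}$ satisfies $|F\cap B_s(x)|\leq Ct^{2-\delta}s^d$ for all balls, so $\cH^d_\infty(F)\geq ct^\delta$. Letting $t\to0$, we see that the exponent in \eqref{eq:remez} is at least $k/\delta$. Finally, \eqref{eq:growth} holds with this $k$, but $|Du|^{-2/k}$ is not locally integrable.
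\end{ex}

\section{On stationary maps into general targets}\label{sec:stat}

Without (P3), the energy may concentrate on a set of codimension two while the gradient is small everywhere else. This rules out a uniform $A_\infty$ estimate, but smallness can still be propagated around the concentration set.

\begin{proof}[Proof of Theorem \ref{thm:stat}]
(i) Composing the harmonic sphere with the inverse stereographic projection, we obtain a non-constant harmonic map $w\colon\R^2\to N$ with $|Dw(z)|\leq C(1+|z|)^{-2}$. The maps $u_j(x):=w(jx_1,jx_2)$ are smooth and harmonic. Their energies in $B_1$ and $B_4$ stay between two positive constants, so $K(u_j)$ is bounded. However, $|Du_j|\leq C/j$ on $\{|x_1|\geq\frac12\}$, so \eqref{eq:remez} cannot hold with a uniform constant. Moreover, for every $q>1$ and large $j$,
\[
\bigg(\fint_{B_1}|Du_j|^q\,dx\bigg)^{\frac1q}\geq cj^{1-\frac2q},\qquad\fint_{B_2}|Du_j|\,dx\leq C\frac{\log j}j.
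\]
Thus $|Du_j|$ satisfies no uniform reverse H\"older inequality, and its $A_\infty$-constants degenerate.

(ii) We may assume that $u$ is not constant. As in the proof of Lemma \ref{lem:spread}, it is then not constant in any ball. For $t\leq\frac1{32}$ let $Y_t:=\{x\in B_{7/2}:E(u,x,8t)>\e_0\}$. As in \eqref{eq:Pk}, this set is covered by $Ct^{2-n}$ balls of radius $t$. Hence $\cH^d_\infty(Y_t)\leq Ct^\delta$, and the projection of $Y_t$ onto any hyperplane has $\cH^{n-1}$-measure at most $Ct$. Fix $t_0$ with $Ct_0^\delta\leq\eta/2$. Then fix $t<t_0$ such that $Ct$ is less than the measure of an $(n-1)$-dimensional disk of radius $t_0$. From now on constants may depend on $t$.

Let $y,z\in B_3\setminus Y_{t_0}$. By the choice of $t$, there is $\xi\perp y-z$ with $|\xi|<t_0$ such that the segment $[y+\xi,z+\xi]$ avoids $Y_t$. By (P2), in the $3t$-neighborhood of the polygonal path through $y$, $y+\xi$, $z+\xi$, $z$, the map $u$ is regular and $|Du|\leq A:=C/t$. For points $x$ on this path put
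\[
\ell(x):=1+\log\frac A{S(x,t)}.
\]
Corollary \ref{cor:chain}, applied to $u_{x,3t}$ with $R=\frac13$, gives $\ell(x')\leq C\ell(x)$ when $|x-x'|\leq t$. The path has length at most $7$, so $\ell(z)\leq C\ell(y)$.

Now cover $B_3\setminus Y_{t_0}$ by $Ct^{-n}$ balls $B_t(z)$ centered in this set. By \eqref{eq:linremez} applied to $u_{z,3t}$, if $C'$ is large then the sets
\[
\{x\in B_t(z):|Du(x)|<e^{-C'\ell(z)}S(z,t)\}
\]
have total content at most $\eta/2$. Let $Z$ be their union with $Y_{t_0}$. Given $x,y\in B_3\setminus Z$, choose a ball $B_t(z)$ of the cover containing $x$. Then
\[
\log\frac A{|Du(x)|}\leq(C'+1)\ell(z)\leq C\ell(y)\leq C\Big(1+\log\frac A{|Du(y)|}\Big),
\]
which is the desired estimate with $\alpha=1/C$.
\end{proof}

\begin{rem}
For some targets, \eqref{eq:remez} fails even if the constant may depend on the map. Jiang, Li and Yu \cite[Theorem 1.1]{JLY} construct stationary harmonic maps on a flat three-torus whose singular set has dimension one. For such a map, $|Du|^2$ cannot be locally an $A_\infty$-weight. Otherwise $Du\in L^q$ for some $q\in(2,3)$, and (P2) would give $\dim_\cH\Sigma(u)\leq3-q<1$.
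\end{rem}

\section{Future directions and open problems}\label{sec:probs}

We close with three questions that our method does not answer.

\begin{prob}[The endpoint]
Do Propositions \ref{prop:cartan} and \ref{prop:maps} hold with $\beta=\delta$?
\end{prob}

The loss comes from the exponent $\e$ in Lemma \ref{lem:count}. Removing it there would also bound $\cH^{n-2}(\{Dv=0\}\cap B_R)$ by a power of $K$ for Lipschitz coefficients; compare \cite{NV,FGJW}.

\begin{prob}[Dependence on the energy]
How does the constant in Theorem \ref{thm:main} grow with $\Lambda$?
\end{prob}

Our proof is explicit in $K$ but not in $\Lambda$, because Lemma \ref{lem:spread} is proved by compactness.

\begin{prob}[Negative powers for stationary maps]
Let $u$ be a non-constant stationary harmonic map into an arbitrary closed manifold. Is $|Du|^{-\gamma}$ integrable near each point, for some $\gamma>0$?
\end{prob}

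Theorem \ref{thm:stat}(i) does not exclude this, while the exponent $\alpha$ in our proof of Theorem \ref{thm:stat}(ii) degenerates too quickly as $\eta\to0$ to imply it.

\end{document}
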